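\documentclass[12pt]{amsart}
\usepackage{a4,amssymb,amsmath,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\round}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Effective log Iitaka fibration]{On effective log Iitaka fibration: the optimal hypothesis and an explicit degree}
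\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sets $\A\subset[0,1]$ for which the log Iitaka fibration of lc pairs with coefficients in $\A$ is effective in every dimension. They are the sets for which no strictly decreasing sequence of sums of elements of $\A$ has a rational limit. This allows real coefficients and is strictly weaker than the descending chain condition. For every such set we give an explicit degree, in all dimensions and all Kodaira dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\Delta)$ be a complex projective lc pair. We write $\kappa(K_X+\Delta)\ge0$ if one of the systems $|\round{m(K_X+\Delta)}|$ is nonempty. For suitable $m$ these systems then induce the log Iitaka fibration. A basic problem is to find a single $m$ that works for all pairs of a given dimension with coefficients in a given set $\A$.

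For varieties of general type such an $m$ exists by \cite{HM,Ta}. For pairs of log general type it exists by \cite{HMX}, provided $\A$ satisfies the descending chain condition (DCC). In lower Kodaira dimension, the bounds of \cite{FM,VZ,BZ} involve invariants of the general fiber. Todorov and Xu \cite[Theorem 1.2]{TX} treated klt pairs of dimension at most four and Kodaira codimension two. They obtained an explicitly computable $m$ for every rational DCC set $\A$. Threefolds were settled in \cite{CHL}. Recently OpenAI proved the existence of $m$ in all dimensions for smooth varieties \cite{O2} and for finite rational sets \cite{O3}, and Hu, Liu and Shen \cite[Corollary 1.2]{HLS} proved it for all rational DCC sets. These last results are existence statements and give no value of $m$. This leaves the following question.

\begin{question}
For which sets $\A$ does a uniform $m$ exist in every dimension, and how is it computed from $\A$?
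\end{question}

The answer involves the following condition, in which sums are finite and repetitions are allowed.
\begin{itemize}
\item[$(\star)$] \emph{No strictly decreasing sequence of sums of elements of $\A$ converges to a rational number.}
\end{itemize}
For a positive integer $N$ put
$$\A_N=\Big\{\frac{r-1+\sigma}{r}\ \Big|\ r\in\Z_{>0},\ \sigma\le1\text{ is a sum of elements of }\A\cup\{0,\tfrac1N\}\Big\}.$$
Let $\gamma(N)$ be the least positive integer $\gamma$ such that, for all $a_1,\dots,a_s\in\A_{N!}$ and all integers $0\le j\le N$,
\begin{itemize}
\item[(i)] if $\sum a_i>j$, then $\sum a_i\ge j+1/\gamma$;
\item[(ii)] if $\sum a_i=j$ and the $a_i$ are rational, then all $\gamma a_i$ are integers.
\end{itemize}
This is an arithmetic invariant of $\A$, of the kind used in \cite{AM} and \cite{TX}. It is finite under $(\star)$, see (\ref{gamma}). We write $\gamma^{\circ h}$ for its $h$-th iterate. Our main result is:

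\begin{thm}\label{THM}
Let $\A\subset[0,1]$ be any set of real numbers.
\begin{enumerate}
\item Assume $(\star)$, and put
$$m(n,\A)=\gamma^{\circ h}(n+3),\qquad h=10^{4n+3}.$$
Let $(X,\Delta)$ be an lc pair of dimension $n$ with coefficients in $\A$ and $\kappa(K_X+\Delta)\ge0$. Then $\round{m(K_X+\Delta)}$ induces the Iitaka fibration for every positive multiple $m$ of $m(n,\A)$.
\item If $(\star)$ fails, then in some dimension there is no uniform $m$. This happens already for log smooth klt pairs, both of log general type and of Kodaira codimension two.
\end{enumerate}
\end{thm}

\begin{rmk}
Every DCC set satisfies $(\star)$. So does any sequence of rational numbers decreasing to an irrational number, although it is not DCC. So does any compact set of algebraically independent numbers, and such a set may be uncountable.

Suppose that $\A$ consists of numbers $1-u/(N_0r)$ with integers $r\ge1$ and $0\le u\le N_0$. This covers finite rational sets and the standard coefficients. For $N\ge\max(N_0,2)$, conditions (i) and (ii) concern sums of at most $s=(N+1)N!^2$ unit fractions, and the usual greedy estimate gives $\gamma(N)\le N!\cdot((2s)^{2^s})!$. We make no claim that the size of $m(n,\A)$ is close to optimal.
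\end{rmk}

As in \cite{TX}, the key tool is the canonical bundle formula $K_X+\Delta\sim_\R f^*(K_Y+B_Y+M)$, where $B_Y$ is the discriminant and $M$ is the moduli part. The next theorem extends \cite[Theorem 1.3]{TX}. Without a value for the constant, it is known for rational DCC sets \cite{O2,O3,HLS}.

\begin{thm}\label{rel}
Assume $(\star)$. Let $(X,\Delta)$ be lc with coefficients in $\A$, and let $f:X\to Y$ be a contraction of relative dimension $k$ with $K_X+\Delta\sim_{\R,Y}0$. Suppose that the horizontal part of $\Delta$ is rational, and put $m=m(k,\A)$. Then $m(K_F+\Delta_F)\sim0$ on the general fiber, and $M$ can be chosen so that $mM$ is Cartier on a model where it descends.
\end{thm}

To obtain explicit constants, and to do without DCC, we cannot quote the known boundedness theorems. Section 3 therefore proves the statements we need from \cite{HMX,BZ} anew. It follows the inductive scheme of \cite{HMX}, but replaces bounded families by a volume estimate on the boundary of an ample model. Projections to $\P^n$ are also used to estimate thresholds in \cite{BDY}, and the passage from local volumes to Cartier indices is as in \cite{HQZ}.

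Several ideas in Sections 4 and 5 are due to OpenAI: the quotient of $Y\times Y$ by a diagonal action, the degeneration of the Beauville--Bogomolov factors one at a time, weights over curves, and the use of Stein degrees \cite{O2,O3,O4}. We replace their Frobenius and chain arguments by a Wronskian and the splitting of divisors on a product, and we bound the degree of an lc place directly.

Section 2 constructs the fibrations on which the inductions run. Section 3 treats $\epsilon$-log canonicity and pairs of log general type. Sections 4 and 5 bound indices and denominators. Section 6 completes the proofs of (\ref{THM}) and (\ref{rel}).

\subsection*{Notations and Conventions}

Varieties are normal and projective over $\C$ unless we say otherwise, and boundaries are real. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. An $\R$-Cartier divisor and its pullbacks are denoted by the same letter.

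A pair $(X,B+M)$ is a generalized pair as in \cite{BZ}. Thus $M$ is a nef divisor on a higher model, and the letter $M$ also denotes its trace on any model. Log discrepancies are written $a(E,X,B+M)$. A pair is \emph{Calabi--Yau} if it is lc and $K_X+B+M\equiv0$. We say that $B+M$ has \emph{type $N$} if the coefficients of $B$ lie in $\A_N$ and $NM$ is Cartier on the higher model.

We use the following facts from \cite[Section 4]{BZ}. Dlt models exist. For an lc pair on a $\Q$-factorial klt variety, one can extract any single divisor of log discrepancy less than $1$, and one can run an MMP to a Mori fiber space if the adjoint divisor is not pseudo-effective. A klt pair with big adjoint divisor has a good minimal model. Finally, let $(X,S+\tau(B+M))$ be lc, with $S$ prime, $\tau>0$ and $B+M$ of type $N$. Then each coefficient given by adjunction to the normalization $S^\nu$ either equals $1$, with no contribution from $B+M$, or has the form $(r-1+\tau\sigma)/r$. Here $\sigma$ is a sum of coefficients of $B$ and copies of $1/N$, in which every component of $B$ through the given point occurs.

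If $\sigma\le1$ is a sum of elements of $\A_N$, then $(r-1+\sigma)/r\in\A_N$. Indeed, when $\sigma<1$ at most one summand is $\ge1/2$, and one substitutes. So type $N$ is preserved by adjunction and by finite quotients.

The only recent result that we use is the following qualitative one.

\begin{thm}[{\cite[Theorem 11.1]{O1}, \cite[Theorem 1.1]{HJL}}]\label{GMM}
An lc pair $(X,\Delta)$ whose adjoint divisor is pseudo-effective (over a base) has a good minimal model (over that base).
\end{thm}

\begin{lemma}\label{gamma}
Under $(\star)$ the number $\gamma(N)$ is finite. It is nondecreasing in $N$ and divisible by $N!$.
\end{lemma}

\begin{proof}
By $(\star)$ the nonzero elements of $\A_{N!}$ are bounded away from $0$, so bounded sums have boundedly many nonzero terms. Suppose that sums greater than $j$ converge to $j$. Along a subsequence the number of terms is constant, and in each term $(r-1+\sigma)/r$ the integer $r$ is constant or tends to infinity. Replace the terms of the second kind by $1$. The sums still exceed $j$ and converge to $j$. Multiply by the remaining denominators $r$, and subtract the multiple of $1/N!$ that occurs, which we may assume constant. The result contradicts $(\star)$. This gives (i).

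If $j$ had infinitely many expressions as a sum of nonzero terms, there would be a convergent sequence of distinct tuples with sum $j$. The termwise maximum of two consecutive tuples has sum greater than $j$, and these sums tend to $j$. This contradicts (i), so (ii) can be met. The last assertions are clear.
\end{proof}

From now until Section 6 we assume $(\star)$. In dimension $n$, a quantity is \emph{bounded} in terms of some given numbers if it is at most $\gamma^{\circ h}(x)$, where $h$ depends only on $n$, and $x$ is any integer that exceeds those numbers and $1000n^2$. If $p$ is bounded then so is $p!$, so bounded integers have a bounded common multiple. We count the iterations in Section 6.

\section{Successive minima}

Let $L$ be a big and semiample $\Q$-divisor on an $n$-fold $X$. For a very general point $x$, let $Z_t(x)$ be the intersection of the supports of all effective $D\sim_\Q L$ with $\mult_xD>t$. Put
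$$t_i=t_i(L)=\min\{t\mid\dim_xZ_t(x)\ge i\},\qquad 0<t_1\le\dots\le t_n.$$
These are the successive minima of Ambro and Ito \cite{AI}, in increasing order. By \cite{AI}, $t_1$ is the Seshadri constant at $x$, $t_n$ is the supremum of the numbers $\mult_xD$, and
$$t_1^n\le L^n\le t_n^n,\qquad L^n\le n!\,t_1\cdots t_n.$$
By the differentiation lemma (\cite[Proposition 2.3]{EKL}, \cite[Section 3]{AI}), every component $F$ of $Z_t(x)$ through $x$ satisfies
\begin{equation}\label{diff}
\mult_FD\ge\mult_xD-t\quad\text{for all }0\le D\sim_\Q L.
\end{equation}
We also use a standard consequence of Nadel vanishing. For a Weil divisor $G$ on a $\Q$-factorial $X$,
\begin{equation}\label{PB}
t_1(L)>2n\ \text{ and }\ K_X+L\preceq G\quad\Longrightarrow\quad|G|\text{ is birational.}
\end{equation}

We say that $L$ has a \emph{gap at $d$} if $t_{d+1}>3t_d$. That gaps produce fibrations is an idea going back to Nakamaye and Hwang--Keum; see also \cite[Lemma 3.2]{HLS}.

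\begin{prop}\label{fib}
Suppose that $L$ has a gap at $d$, and put $\lambda=3n/t_{d+1}$. Then $L$ canonically determines a rational fibration of $X$ whose very general fiber $F$ has dimension $d$ and satisfies
$$L^d\cdot F\le2^nn!\,t_d^d.$$
Moreover $F$ is an exceptional lc center of $(X,\Delta)$ for some $0\le\Delta\sim_\Q\lambda'L$ with $\lambda'\le\lambda$.
\end{prop}

\begin{proof}
Put $t=t_d$, and let $F$ be a $d$-dimensional component of $Z_t(x)$ through $x$. It is also a component of $Z_{2t}(x)$. Let $y\in F$ be very general; then $y$ is very general in $X$. By \eqref{diff} we have $Z_t(y)\subset Z_{2t}(x)$, so $Z_t(y)=F$ near $y$. Thus for very general $x$ the set $Z_t(x)$ has a single component $F_x$ through $x$, and $F_y=F_x$ for very general $y\in F_x$. The map $x\mapsto[F_x]$ to the Chow variety is the fibration.

For $i>d$ take $u_i$ slightly less than $t_i$, and a general $D_i\sim_\Q L$ with $\mult_xD_i>u_i$. The divisors $D_n,\dots,D_{d+1}$ meet properly at $x$. Intersect them in this order, discarding at each step the components that miss $x$. Since $L$ is nef, \eqref{diff} gives
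$$(L^d\cdot F)\prod_{i>d}(u_i-t)\le L^n\le n!\,t_1\cdots t_n,$$
and the degree bound follows.

At the generic point of $F$, the system containing $D_{d+1}$ has base locus $F$ and multiplicity at least $t_{d+1}/2$. Its lc threshold there is at most $2n/t_{d+1}$. Averaging general members and tie breaking \cite[Section 8.7]{Ko} give $\Delta$.
\end{proof}

Assume in addition that $X$ is $\Q$-factorial and klt, and that $B+M$ has type $N$. The pair need not be lc. Take a log resolution $X'\to X$ on which $M$ descends and the fibration is a morphism. From now on $F$ denotes a very general fiber in $X'$.

Let $E\subset X'$ be an exceptional divisor or a component of the strict transform of $B$. Let $r_E$ be the least positive integer such that $r_E\ord_EG\in\Z$ for all Weil divisors $G$ on $X$. It exists because $\mathrm{Cl}(X)/\mathrm{Pic}(X)$ is finite. The number
$$\sigma_E=r_E\big(a(E,X)-a(E,X,B+M)\big)$$
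is a sum of elements of $\A_N$. Put
$$b_E=\min\Big\{1,\frac{r_E-1+\sigma_E}{r_E}\Big\},\qquad B_F=\sum b_EE|_F,\qquad M_F=M|_F.$$
Then $(F,B_F+M_F)$ is log smooth, lc and of type $N$. The next lemma is a variant of the adjunction on lc centers in \cite{HMX,Bi}.

\begin{lemma}\label{adj}
\begin{enumerate}
\item Let $(X,B'+\tau M)$ be lc with $B'\le B$ and $0\le\tau\le1$, and let $\Lambda$ be its crepant boundary on $X'$. Then $\Lambda|_F\le B_F$. In particular, if $K_X+B'+\tau M$ is big, then so is $K_F+B_F+M_F$.
\item If $K_X+B+M\preceq qL$ with $q\ge0$, then for all $c\ge0$
$$\vol(K_F+B_F+M_F+cL|_F)\le(q+\lambda+c)^d\,L^d\cdot F.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $r_E\,a(E,X)$ is a positive integer.

For (2), let $\nu:F\to\bar F$ be the birational morphism to the normalization of the image of $F$ in $X$. Subadjunction \cite[Theorem 8.6.1]{Ko} gives
$$(K_X+\Delta)|_{\bar F}\sim_\Q K_{\bar F}+\Theta+J,$$
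where the discriminant $\Theta$ is effective and $J$ is the pushforward of a nef divisor.

Let $P$ be a component of $E|_F$ that is not contracted by $\nu$. We claim that its coefficient $\theta$ in $\Theta$ is at least $1-1/r_E$. Choose a Weil divisor $G$ such that $\ord_EG$ has denominator $r_E$. Near the generic point of the image of $P$, take the index one cover of $G$. It is \'etale at the generic point of $F$. A normalized component $\tilde F$ of the preimage of $F$ is again an exceptional lc center, so its discriminant is effective. The coefficient of $P$ in $G|_{\bar F}$ has denominator $r_E$, while $G$ is Cartier on $\tilde F$. Hence the ramification index $e$ of $\tilde F\to\bar F$ over $P$ is at least $r_E$. By the base change formula for discriminants \cite[Lemma 5.1]{Am1}, the coefficient upstairs is $1-e(1-\theta)$. It is nonnegative, and the claim follows.

The pullback of $B+M$ from $X$ to $X'$ is $\sum(\sigma_E/r_E)E+M$. So the claim shows that
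$$K_F+B_F+M_F\preceq(K_X+B+M+\Delta)|_F+(\text{a $\nu$-exceptional divisor}).$$
This gives (2).
\end{proof}

\begin{cor}\label{round}
Suppose that lc pairs of type $N$ and dimension less than $n$ with big adjoint divisor have volume at least $v$, where $0<v\le1$. Put $C=6n\,2^nn!/v$. Assume $K_X+B+M\preceq qL$, and read $1/q=\infty$ if $q=0$. If $K_F+B_F+M_F$ is big for the gap at $d$, then
$$t_d\ge C^{-1}\min\{1/q,\,t_{d+1}\}.$$
If it is big for every gap, then $t_1\ge C^{-n}\min\{1/q,\,t_n\}$.
\end{cor}

\begin{proof}
By (\ref{fib}) and (\ref{adj}) we have $v\le2^nn!\,(q+3n/t_{d+1})^dt_d^d$. This gives the first inequality, which is trivial when there is no gap at $d$. The second follows by iteration.
\end{proof}

\section{$\epsilon$-log canonicity and volumes}

This section proves two theorems by induction on the dimension $n$. The first is a version in all dimensions of the result of Alexeev and Mori used in \cite[Section 2]{TX}. The second makes \cite[Theorem 1.3]{BZ} explicit under $(\star)$.

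\begin{thm}\label{gap}
There is $\delta>0$, with $1/\delta$ bounded in terms of $N$, which has the following property. Let $\dim X\le n$, let $B+M$ have type $N$, and let $(X,B'+\tau M)$ be Calabi--Yau with
$$(1-\delta)B\le B'\le B,\qquad1-\delta\le\tau\le1.$$
Then $P=(B-B')+(1-\tau)M$ has degree zero with respect to an ample divisor. In particular $B'=B$.
\end{thm}

\begin{thm}\label{big}
Let $(X,B+M)$ be lc of type $N$ and dimension at most $n$, with $K_X+B+M$ big.
\begin{enumerate}
\item If $X$ is $\Q$-factorial and klt, then $K_X+(1-\delta)(B+M)$ is pseudo-effective.
\item Suppose that $X$ is $\Q$-factorial, the pair is $1/N$-lc, $NB$ is integral and $K_X+B+M$ is nef. Then the Cartier indices of Weil divisors on $X$ are bounded in terms of $N$ and $\vol(K_X+B+M)$.
\item There is $m$, bounded in terms of $N$, such that $|\round{m(K_X+B+M)}|$ is birational. In particular the volume is at least $m^{-n}$.
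\end{enumerate}
\end{thm}

Assume both theorems in dimension less than $n$. Thus (\ref{round}) holds with $C$ bounded. The volume of a point is $1$.

\begin{lemma}\label{neg}
Let $(W,\Sigma+M)$ be a log smooth lc (resp.\ klt) pair with $M$ nef on $W$, and suppose that it has a birational ample model $Y$. Let $\Lambda$ be a divisor such that $K_W+\Lambda+M$ is nef and $\Lambda\le\Sigma$ along every divisor not contracted on $Y$. Then $(W,\Lambda)$ is sub-lc (resp.\ sub-klt).
\end{lemma}

\begin{proof}
On a common resolution, let $\Lambda'$ and $\Sigma'$ be the crepant boundaries of $(W,\Lambda)$ and $(Y,\Sigma_Y+M)$. Then $\Lambda'-\Sigma'$ is nef over $Y$ and its pushforward is $\le0$. So $\Lambda'\le\Sigma'$ by the negativity lemma.
\end{proof}

The main estimate is the following.

\begin{prop}\label{cartier}
Let $X$ be $\Q$-factorial of dimension $n$, let $B+M$ have type $N$, and let $q\in\Z_{>0}$ and $0<\tau\le1$. Assume that $(X,\tau(B+M))$ is $1/q$-lc with nef adjoint divisor, and that $K_X+\tau'(B+M)$ is big for $\tau'>\tau$. Let $L$ be a big and semiample Weil divisor with
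$$K_X+\lceil B\rceil+2NM\preceq qL.$$
Then $1/t_1(L)$ is bounded in terms of $q$. Moreover there is $p$, bounded in terms of $q$ and $L^n$, such that $pG$ is Cartier for every Weil divisor $G$.
\end{prop}

\begin{proof}
Apply Section 2 to $\lceil B\rceil+2NM$, which has type $1$. For $\tau'$ slightly greater than $\tau$ the pair $(X,\tau'(B+M))$ is klt. So (\ref{adj})(1) and (\ref{round}) give
\begin{equation}\label{t1}
t_1\ge C^{-n}\min\{1/q,\,t_n\}.
\end{equation}
Put $H=lL$ with $l=\lceil\max\{2q,5n/t_1\}\rceil$. Since $L^n\le t_n^n$, the number $H^n\ge1$ is bounded in terms of $q$ and $L^n$. We have $K_X+\lceil B\rceil+2NM\preceq H/2$. By \eqref{PB}, both $|H|$ and $|2H-K_X|$ are birational.

\emph{Step 1. There is $\beta>0$, with $1/\beta$ bounded, such that $(X,\beta G)$ is lc for all $G\in|(n+4)H|$.}

Take a log resolution $W$ of $(X,B+G)$ on which $M$ descends and the mobile part $A$ of $|H|$ is free. Let $\Sigma$ have coefficient $1$ on the support of the pullback of $G$. Let it have coefficient $1-1/q$ on the remaining exceptional divisors and components of $B$. Put
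$$L_W=K_W+\Sigma+NM+3nA.$$
This divisor is big. For small $\eta>0$ it is $\Q$-linearly equivalent to the adjoint divisor of the klt pair with boundary $\Sigma-\eta G$ and nef part $NM+3nA+\eta(n+4)H$. So it has an ample model $(Y,L_Y)$, on which the original pair is lc.

Let $E$ be a component of $\round{\Sigma_Y}$. Adjunction gives an lc pair of type $1$ on $E^\nu$, so $L_Y^{n-1}\cdot E\ge v$, with $v$ as in (\ref{round}). On a common resolution $G$ and $L_Y$ are nef, and the pushforward of $G+L_Y$ to $X$ is $\preceq(5n+9)H$. Therefore
$$v\cdot\ord_EG\le G\cdot L_Y^{n-1}\le(G+L_Y)^n\le(5n+9)^nH^n.$$
Put $\beta=v/\big(q(5n+9)^nH^n\big)$, and let $\Lambda$ be the crepant boundary of $(X,\beta G+\tau(B+M))$ on $W$. Then $\Lambda\le\Sigma$ along every divisor not contracted on $Y$, and $K_W+\Lambda+NM+3nA$ is nef. By (\ref{neg}) the pair $(X,\beta G+\tau(B+M))$ is lc.

\emph{Step 2. Put $c=H^n(1+1/\beta)$. Then $w(D)\le c\,a(w,X)$ for every divisorial valuation $w$ and all $0\le D\sim_\Q H$.}

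Choose general sections $s_0,\dots,s_n$ of $H$, ordered so that $w(s_0)$ is minimal, and put $x_i=s_i/s_0$. The form $s_0^{n+1}dx_1\wedge\dots\wedge dx_n$ defines an effective divisor $R\in|K_X+(n+1)H|$. The restriction of $w$ to $\C(x_1,\dots,x_n)$ has a center on $\mathbb A^n$, and its log discrepancy there is
$$a(w,X)+w(R)-(n+1)w(s_0)\le a(w,X)+w(R).$$

Let $0\ne s\in H^0(mH)$ and $u=s/s_0^m$. Take an irreducible polynomial relation $\sum f_i(x)u^i=0$. Its degree in $x$ is at most the number of points over a general line of $\P^n$ at which $u$ takes a given general value. This number is at most $mH\cdot A^{n-1}\le mH^n$. If $w(u)>0$, the relation gives $w(u)\le w(f_0)$. The lc threshold of $f_0$ on $\mathbb A^n$ is at least $1/\deg f_0$. So in all cases
$$w(s)/m\le w(s_0)+H^n\big(a(w,X)+w(R)\big).$$
Now apply Step 1 to $G=R+\dv s_0+R'$, with $R'\in|2H-K_X|$.

\emph{Step 3.} Let $w$ be centered at a closed point $x$. Counting sections gives divisors $D\sim_\Q H$ with $w(D)$ at least any given number below $(H^n/\vol(w))^{1/n}$. By Step 2 we get $a(w,X)^n\vol(w)\ge c^{-n}$. The normalized volume of $x\in X$ is the infimum of these numbers \cite{LX}. By \cite[Corollary 1.4]{XZ}, the Cartier index at $x$ of any Weil divisor is at most $n^n$ divided by the normalized volume. So we can take $p=\lceil(nc)^n\rceil!$.

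Finally, if $L^n\ge1$ then $t_n\ge1$. If $L^n<1$, then $p$ is bounded in terms of $q$, and $t_n^n\ge L^n\ge p^{-n}$. In both cases \eqref{t1} bounds $1/t_1$.
\end{proof}

For curves, (\ref{gap}) follows at once from property (i) of $\gamma$. So in the next two lemmas and in the proof of (\ref{gap}) we assume $n\ge2$. Let $\delta'$ be the minimum of $1/(2\gamma(N))$ and the constant $\delta$ in dimension $n-1$. If $\sigma$ is a sum of elements of $\A_N$ and $(1-\delta')\sigma\le1$, then $\sigma\le1$.

\begin{lemma}\label{local}
Let $X$ be $\Q$-factorial and klt of dimension $n$, let $B+M$ have type $N$, and let $1-\delta'\le\tau<1$.
\begin{enumerate}
\item Let $(X,S+\tau(B+M))$ be lc with $S$ prime, and let $X\to T$ be a morphism. If $K_X+S+\tau(B+M)\equiv_T0$ and $B+M$ is ample over $T$, then $S$ is generically finite over its image in $T$.
\item If $(X,\tau(B+M))$ is lc, then so is $(X,B+M)$.
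\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, apply adjunction to $S^\nu$ and restrict to a general fiber of its Stein factorization over $T$. We get a Calabi--Yau pair of positive dimension less than $n$. In its coefficients $(r-1+\tau\sigma)/r$ we have $\sigma\le1$, so replacing $\tau$ by $1$ gives data of type $N$. The difference $P$ is the restriction of $(1-\tau)(B+M)$, which is ample. This contradicts (\ref{gap}).

(2) Otherwise, increase $\tau$ to the lc threshold. Every lc place is then exceptional. Extract one of them, say $S$. On the extraction, $B+M$ is ample over $X$, which contradicts (1) with $T=X$.
\end{proof}

The next argument is that of \cite[Lemma 6.1]{HMX}.

\begin{lemma}\label{upper}
Let $X$ be $\Q$-factorial of dimension $n$, and let $B+M$ have type $N$. If $(X,\tau(B+M))$ is klt Calabi--Yau with $1-\delta'/2\le\tau\le1$, then $\vol(-K_X)\le V:=(4n/\delta')^n$.
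\end{lemma}

\begin{proof}
Otherwise some $0\le D\sim_\Q-K_X$ has multiplicity greater than $4n/\delta'$ at a smooth point. So there is $0<\eta<\delta'/4$ such that, with $\tau_1=(1-\eta)\tau\ge1-\delta'$, the pair $(X,\eta D+\tau_1(B+M))$ is Calabi--Yau but not klt. Let $S$ be an lc place. Extract it if it is exceptional, and remove it from $B$ and $D$. On the resulting model $Y$ we have
$$K_Y+S+\tau_1(B+M)\equiv-\eta D,\qquad K_Y+S+\tau(B+M)\equiv aS$$
with $a>0$. Run a $(-S)$-MMP to a Mori fiber space, still denoted $Y\to T$. Then $S$ and $B+M$ are ample over $T$, and $K_Y+S+\tau_2(B+M)\equiv_T0$ for some $\tau_2\in[\tau_1,\tau)$. The pair $(Y,S+B+M)$ is lc by (\ref{local})(2). If $\dim T>0$, the general fiber contradicts (\ref{gap}). If $\dim T=0$, we contradict (\ref{local})(1).
\end{proof}

\begin{proof}[Proof of (\ref{gap})]
Let $v$ be as in (\ref{round}), and put $\epsilon=\min\{\delta'/2,\,v/(5V)\}$. Consider a counterexample with $\delta\le\epsilon$. Pass to a dlt model and run a $(-P)$-MMP. It ends with a Mori fiber space on which $P$ is relatively ample. By induction the base is a point. So we may assume that $X$ is $\Q$-factorial and klt with $\rho(X)=1$, and that $K_X+B+M$ is ample. By (\ref{local}), $(X,B+M)$ is lc. After changing $\tau$, the pair $(X,\tau(B+M))$ is klt Calabi--Yau with $1-\delta\le\tau<1$. By (\ref{upper}), $(-K_X)^n\le V$.

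If $S$ were a component of $\round B$, adjunction would give
$$v\le(K_X+B+M)^{n-1}\cdot S\le\Big(\frac{1-\tau}{\tau}\Big)^{n-1}\frac V\tau\le4\epsilon V<v.$$
So $\round B=0$ in every such counterexample of Picard number one.

It follows that $(X,\tau(B+M))$ is $\epsilon$-lc. Indeed, suppose that $S$ has log discrepancy less than $\epsilon$. Extract it if necessary, raise its coefficient in $B$ to $1$, and run a $(-S)$-MMP. As above, we reach a counterexample of Picard number one for $\delta=\epsilon$, and now $\round B\ne0$.

Since $\lceil B\rceil\le\gamma(N)B$, Proposition (\ref{cartier}) applies to $L=-K_X$ and gives a bounded $p$. Put
$$j=(-pK_X)^{n-1}\cdot(-K_X),\qquad\sigma=(-pK_X)^{n-1}\cdot(B+M).$$
Then $j$ is a positive integer not exceeding $J=N+\lceil p^nV\rceil$, and $\sigma=j/\tau>j$ is a sum of elements of $\A_N$. So $\sigma\ge j+1/\gamma(J)$, and $1-\tau\ge1/(2J\gamma(J))$. Hence the theorem holds with $\delta=\min\{\epsilon,\,1/(3J\gamma(J))\}$.
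\end{proof}

\begin{proof}[Proof of (\ref{big})]
(1) Otherwise, run an MMP for $K_X+(1-\delta)(B+M)$ to a Mori fiber space. There $K_X+B+M$ is relatively ample, so $K_X+\tau(B+M)$ is relatively trivial for some $\tau\in(1-\delta,1)$. This pair is lc, by (\ref{local}) if $n\ge2$. The general fiber contradicts (\ref{gap}).

(2) Put $L=N(K_X+B+M)$. By (1) we have $K_X+\lceil B\rceil+2NM\preceq(1+2/\delta)L$, so (\ref{cartier}) applies. It also shows that $1/t_1(L)$ is bounded in terms of $N$ alone.

(3) Pass to a log resolution on which $M$ descends, giving the exceptional divisors coefficient $1$. By (1), $K_X+(1-\delta/2)B+M$ is big. The nonzero coefficients of $B$ are at least $1/\gamma(N)$. So there are a bounded multiple $N'$ of $N$ and a divisor $B'$ such that $N'B'$ is integral, $\round{B'}=0$ and $(1-\delta/2)B\le B'\le B$. A minimal model of $(X,B'+M)$ is as in (2), with $N'$ in place of $N$. By the bound on $t_1$ and \eqref{PB}, the system $|m(K_X+B'+M)|$ is birational for a bounded multiple $m$ of $N'$.
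\end{proof}

\begin{cor}\label{fano}
Let $(X,B+M)$ be a $\Q$-factorial klt Calabi--Yau pair of type $N$. Then it is $\delta$-lc. If moreover $B$ is rational and $-K_X$ is ample, then $m(K_X+B+M)\sim0$ for some $m$ bounded in terms of $N$.
\end{cor}

\begin{proof}
A divisor of log discrepancy less than $\delta$ contradicts (\ref{gap}), after we extract it and raise its coefficient to $1$. For the second statement, (\ref{upper}) and (\ref{cartier}) bound $(-K_X)^n$ and $p$; for curves this is clear. In the notation of the proof of (\ref{gap}) we now have $\sigma=j$, and every coefficient of $B$ occurs in $\sigma$. Property (ii) of $\gamma$ bounds the denominators of $B$. So a bounded multiple of $K_X+B+M$ is a numerically trivial Cartier divisor on a klt Fano variety, and hence is trivial.
\end{proof}

\section{Bounding the index}

In Sections 4 and 5, Calabi--Yau pairs $(F,B)$ have rational boundary and no nef part, unless one is displayed. By (\ref{GMM}) we have $K_F+B\sim_\Q0$. The \emph{index} is the least $b$ with $b(K_F+B)\sim0$. It is a crepant birational invariant. A \emph{volume form of degree $b$} is a rational $b$-canonical form $\omega$ with $\dv\omega=-bB$.

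\begin{thm}\label{index}
The index of a Calabi--Yau pair of dimension at most $k$ with coefficients in $\A_N$ is bounded in terms of $N$.
\end{thm}

We prove this together with a statement on degenerations. Let $\K$ be the field of Laurent series in $z$ that are algebraic over $\C(z)$. Its finite extensions are the fields $\K(z^{1/e})$, its absolute Galois group is $\hat\Z$, and $\bar\K\cong\C$. A variety over $\K$ has models over a smooth pointed curve $(C,o)$ with local parameter $z$.

Let $(F,B)$ be a geometrically integral Calabi--Yau pair over $\K$, with a volume form $\omega$ of degree $b$. For a divisor $E$ over $o$ on a model of $F$, put
$$w(E)=\frac{1+b^{-1}\ord_E\big(\omega\otimes(dz/z)^b\big)}{\ord_Ez},\qquad\mu(\omega)=\min_Ew(E).$$
The minimum is attained on any log resolution, or on any toroidal model. The number $\mu$ does not change if we replace $\omega$ by a power, or pull it back to a finite crepant cover over $\K$. A scalar factor changes it by an element of $\frac1b\Z$. The base change $z=s^e$ multiplies it by $e$. It is additive on products, as one sees on the fiber product of two semistable models.

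\begin{thm}\label{den}
If $\dim F\le k$, then the denominator of $\mu(\omega)$ is bounded in terms of $b$.
\end{thm}

Both theorems are trivial for $k=0$, and we assume them in dimension less than $k$. In this section we prove (\ref{index}) for klt pairs. We begin with the canonical bundle formula; for the computation of the discriminant compare \cite{FM} and \cite[Lemma 5.7]{HLS}.

\begin{lemma}\label{cbf}
Let $(X,\Delta)$ be lc with coefficients in $\A_N$, and let $f:X\to Y$ be a contraction with $K_X+\Delta\sim_{\R,Y}0$. Suppose that the horizontal part of $\Delta$ is rational, and that (\ref{index}) and (\ref{den}) hold in the dimension of the general fiber. Then there is $p$, bounded in terms of $N$, such that
$$p(K_X+\Delta)\sim p\,f^*(K_Y+B_Y+M),$$
where $(Y,B_Y+M)$ is lc of type $p$. This pair is klt if $(X,\Delta)$ is klt.
\end{lemma}

\begin{proof}
The generic fiber has a volume form $\omega$ of bounded degree $b$. Let $\theta$ be a rational top form on $Y$, and put $K_Y=\dv\theta$. The divisor $\frac1b\dv(\omega\otimes\theta^b)+\Delta$ is vertical and $\R$-linearly trivial over $Y$, so it equals $f^*D$ for an $\R$-Cartier divisor $D$. On every model of $Y$ write $D=K_Y+B_Y+M$, where $B_Y$ is the discriminant. The coefficients of $B_Y$ are at most $1$, and less than $1$ in the klt case.

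By the definition of the discriminant, the coefficient of $M$ at a prime divisor $P$ is the number $\mu=\mu(\omega)$ of the family over a general curve transversal to $P$. In particular $M$ depends only on the generic fiber. It descends to a nef $\Q$-divisor on a smooth model \cite{Am1,FG}. By (\ref{den}), $pM$ is integral there for a bounded multiple $p$ of $bN$.

Let $P$ be a prime divisor on $Y$ itself. Let $E\subset X$ be a divisor dominating $P$, with multiplicity $e$ in $f^*P$ and coefficient $c$ in $\Delta$. Comparing coefficients along $E$, we find that the coefficient of $P$ in $B_Y$ is
$$\frac{e-1+c+e(w(E)-\mu)}{e}.$$
It lies in $\A_p$, because $e(w(E)-\mu)\in\frac1p\Z_{\ge0}$.
\end{proof}

The next proposition treats varieties without fibrations. The variety $Z$ in its proof, and the idea of bounding its Seshadri constant from above, come from \cite{O2}.

\begin{prop}\label{diag}
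Let $V$ be a $\Q$-factorial klt $k$-fold with $K_V\sim_\Q0$ of index $r$, whose index one cover $Y$ is terminal. Assume that every effective divisor on $V$ of positive Iitaka dimension is big. Then $r$ is bounded.
\end{prop}

\begin{proof}
The Albanese map of $Y$ is surjective with connected fibers, by Kawamata's theorem, and it is equivariant for the Galois group $\Z/r$. So if $h^1(\cO_Y)>0$, our assumption forces $Y$ to be birational to an abelian variety. Then $\varphi(r)\le\binom{2k}{k}$, where $\varphi$ is Euler's function.

Assume now that $h^1(\cO_Y)=0$, so that $\mathrm{Cl}(Y\times Y)$ is generated by pullbacks from the two factors. Let $Z$ be the quotient of $Y\times Y$ by the diagonal action of $\Z/r$. The map $Z\to V\times V$ has degree $r$. Every divisor on $Z$ is $\Q$-linearly equivalent to the pullback of some $G_1\boxplus G_2:=\mathrm{pr}_1^*G_1+\mathrm{pr}_2^*G_2$. In particular $Z$ is $\Q$-factorial. Let $L$ be ample on $V$, and let $L_Z$ be the pullback of $L\boxplus L$.

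\emph{Step 1. There is a bounded $c$ with $t_k(L)\le c\,t_1(L)$ and $t_{2k}(L_Z)\le c\,t_1(L_Z)$.}

Let $X$ be $V$ or $Z$, with $B=M=0$. By (\ref{round}) with $q=0$, it suffices to show that $K_F+B_F$ is big for every gap. We have
$$K_F+B_F\equiv\sum\big(a(E,X)-1/r_E\big)E|_F,$$
summed over the exceptional divisors. The variety $X$ has a cyclic quasi-\'etale cover that is terminal. Its ramification index $e$ along $E$ divides $r_E$, and $e\,a(E,X)>1$. So all coefficients in the sum are positive, and it suffices to find a big divisor on $F$ supported on the exceptional locus.

Let $G$ be the polar divisor on $X$ of a nonconstant function that is constant on the fibers. Then $\kappa(G)>0$, and $G|_F$ is effective and supported on the exceptional locus. If $X=V$, then $G$ is big. If $X=Z$, write $G\sim_\Q G_1\boxplus G_2$. By the K\"unneth formula $\kappa(G_1+G_2)>0$, so $G_1+G_2$ is big. The involution $\iota$ exchanging the factors preserves $L_Z$, and hence the fibration. So the big divisor $G+\iota^*G$ has the required restriction.

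\emph{Step 2. We have $t_1(L_Z)\le18\,t_k(L)$.}

Put $u=(L^k)^{1/k}\le t_k(L)$. By Miyaoka's theorem on $Y$, the cotangent sheaf $\Omega$ of $V$ is semistable of degree zero. So is its restriction to a general complete intersection curve $\Gamma$ of members of $|H|$, where $H$ is a large multiple of $L$. Then $\mathcal E=\Sym^j\Omega$ is also semistable of degree zero on $\Gamma$. Restricting successively to the flag that ends in $\Gamma$, we get
\begin{align*}
h^0(V_{\rm reg},\mathcal E(lH))&\le\sum_{a\in\Z_{\ge0}^{k-1}}h^0\big(\Gamma,\mathcal E((l-|a|)H)\big)\\
&\le\operatorname{rk}\mathcal E\cdot\Big(\frac{l^kH^k}{k!}+O(l^{k-1})\Big),
\end{align*}
with an error term independent of $j$.

Fix a rational number $0<s<t_1(L_Z)$. For $m$ large and divisible, $mL_Z$ generates $sm$-jets at a general point. Choose $R=\binom{sm+2k}{2k}$ sections whose jets there form a basis. Their Wronskian is a nonzero section of the determinant of the jet bundle on $Z_{\rm reg}$. As $K_Z\sim_\Q0$, it defines an effective divisor $D\sim_\Q RmL_Z$.

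Over $V_{\rm reg}\times V_{\rm reg}$ the cover $Z$ is \'etale, and the preimage of the diagonal consists of $r$ disjoint copies of $V_{\rm reg}$. Let $S$ be one of them, and put $\tau=s^2/(16u)$. Vanishing to order $\tau m$ along $S$ imposes at most
$$\sum_{j<\tau m}h^0\big(V_{\rm reg},\Sym^j\Omega\,(2mL)\big)\le(1+o(1))\frac{(\tau m)^k}{k!}\cdot\frac{(2mu)^k}{k!}\le\frac R2$$
conditions on $H^0(mL_Z)$. Expand the Wronskian multilinearly in a basis adapted to the order of vanishing along $S$. Each nonzero term involves $R$ distinct basis elements, and at least $R/2$ of them vanish to order at least $\tau m$. Hence $\mult_SD\ge Rm(\tau-s)/2$.

This holds for all $r$ copies. Push $D$ forward to $V\times V$ and restrict it to $V\times\{y\}$ for a very general $y$. We get an effective divisor $\sim_\Q rRmL$ with multiplicity at least $rRm(\tau-s)/2$ at $y$. So $\tau-s\le2t_k(L)$, which gives $s\le18\,t_k(L)$.

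\emph{Step 3.} Since $L_Z^{2k}\ge ru^{2k}$, we have
$$r^{1/2k}\,t_1(L)\le t_{2k}(L_Z)\le18c\,t_k(L)\le18c^2\,t_1(L).$$
Thus $r\le(18c^2)^{2k}$.
\end{proof}

Call a variety \emph{primitive} if every variety of smaller dimension that it dominates rationally is rationally connected. Rationally connected varieties are primitive. So are the irreducible Calabi--Yau and irreducible symplectic varieties of \cite{HP}, by \cite[Theorem 3.2]{LP}. Finite quotients of primitive varieties are primitive.

\begin{prop}\label{prim}
Theorem (\ref{index}) holds for klt pairs $(V,B)$ with $V$ primitive.
\end{prop}

\begin{proof}
If $B=0$, replace $V$ by the quotient of an equivariant terminalization of its index one cover. The crepant boundary has standard coefficients. Then take a small $\Q$-factorialization. So we may assume that $V$ is $\Q$-factorial, and that either $B\ne0$ or the index one cover is terminal.

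Choose an effective divisor $G$ with $\kappa(G)>0$ minimal, taking $G$ ample if this minimum is $k$. Apply (\ref{GMM}) to $(V,B+\eta G)$ for small $\eta>0$. We get a crepant birational contraction $V\dashrightarrow V'$ and a contraction $V'\to W$ with $\dim W=\kappa(G)$. By (\ref{cbf}), $W$ carries a klt Calabi--Yau pair $(W,B_W+M)$ of bounded type $p$, with $B_W$ rational. If $W=V$, we simply take $(V,B)$. It suffices to trivialize a bounded multiple of $K_W+B_W+M$. This divisor is $\Q$-linearly trivial, so we may do this on any birational model. Replace $W$ by a small $\Q$-factorialization.

\emph{(Case 1): $K_W$ is not pseudo-effective.} Run a $K_W$-MMP to a Mori fiber space with base $T$. A general very ample divisor on $T$ pulls back to a divisor on $V$ of Iitaka dimension $\dim T<\kappa(G)$. So $T$ is a point, and (\ref{fano}) applies.

\emph{(Case 2): $K_W$ is pseudo-effective and $\dim W<k$.} Then $B_W=0$, $K_W\equiv0$, and $M\equiv0$ on every model. The index of $K_W$ is bounded by induction. Since $W$ is rationally connected, $pM\sim0$.

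\emph{(Case 3): $K_W$ is pseudo-effective and $W=V$.} Then $B=0$, and (\ref{diag}) applies.
\end{proof}

The following lemma is a version with boundary of the comparison lemma in \cite[Section 3]{O2}.

\begin{lemma}\label{dec}
Let $(F,B)$ be a klt Calabi--Yau pair of dimension $k$. There are a quasi-\'etale cover $(F',B')\to(F,B)$, given by a characteristic subgroup of $\pi_1^{\rm et}(F_{\rm reg})$, and contractions $F'\to F_i$ with the following properties.
\begin{enumerate}
\item The map $(F',B')\to\prod(F_i,B_i)$ is finite, quasi-\'etale and crepant, for klt Calabi--Yau pairs $(F_i,B_i)$.
\item For each $i$, either $F_i$ is rationally connected, or $B_i=0$ and $F_i$ is abelian, irreducible Calabi--Yau or irreducible symplectic.
\item If $g$ is an automorphism of $(F',B')$, possibly semilinear, then $g^{k!}$ descends to every $(F_i,B_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{MW} and \cite[Theorem 1.5]{HP}, some quasi-\'etale cover of $(F,B)$ is a product $\prod F_i^0$ of pairs as in (2), with at most one rationally connected factor and at most one abelian factor. Choose the dimension of the rationally connected factor to be minimal. Then each quasi-\'etale cover of a factor is of the same kind as that factor.

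The fundamental group is finitely generated, so a characteristic cover $F'$ dominates $\prod F_i^0$. In turn $F'$ is dominated by a product $\prod F_i''$ of quasi-\'etale covers of the $F_i^0$. Let $F'\to F_i\to F_i^0$ be the Stein factorizations. Then (1) and (2) hold.

The map to the abelian factor is the Albanese map, so $g$ preserves it. Write the logarithmic tangent sheaf of $(F',\operatorname{Supp}B')$ as $\bigoplus\cT_i$, according to the factors. A nonabelian factor $F_j''$ has no logarithmic vector fields, because the identity component of the automorphism group of the pair is an abelian variety \cite[Proposition 4.6]{Am2} and $h^1(\cO_{F_j''})=0$. By the K\"unneth formula on $\prod F_i''$, we get $\mathrm{Hom}(\cT_i,\cT_j)=0$ whenever $i\ne j$ and $F_j$ is nonabelian.

By the Krull--Schmidt theorem, $g$ permutes the at most $k$ isomorphism classes of indecomposable summands. So $g^{k!}$ carries each $\cT_i$ to an isomorphic subsheaf. It therefore preserves $\bigoplus_{i\ne j}\cT_i$ for each nonabelian $F_j$, and permutes the general fibers of $F'\to F_j$. This contraction is equidimensional by (1), so $g^{k!}$ descends by the rigidity lemma.
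\end{proof}

\begin{proof}[Proof of (\ref{index}) for klt pairs]
Apply (\ref{dec}). By (\ref{prim}), the factors have volume forms $\omega_i$ of a common bounded degree. Their product gives a volume form $\omega$ on $F'$. Let $g$ be in the Galois group of $F'\to F$. Then $g^{k!}$ multiplies $\omega_i$ by a root of unity $\zeta_i$.

If $F_i$ is abelian, then $\varphi(\ord\zeta_i)\le\binom{2k}{k}$. Otherwise the quotient of $(F_i,B_i)$ by $g^{k!}$ is primitive, with coefficients in $\A_N$. By (\ref{prim}) it has a volume form of bounded degree, so the order of $\zeta_i$ is bounded. Thus a bounded power of $\omega$ is Galois invariant, and it descends to $F$.
\end{proof}

\section{Bounding the denominators}

In this section we prove (\ref{den}) and the remaining case of (\ref{index}). We first fix a convenient model.

\begin{lemma}\label{model}
Let $(F,B)$ and $\omega$ be as in (\ref{den}), and put $\mu=\mu(\omega)$. There is a birational model $\cX\to(C,o)$, with special fiber $X_0$ and a horizontal boundary $\cB$, such that $(\cX,\cB+X_{0,\rm red})$ is $\Q$-factorial and dlt, and
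$$\tfrac1b\dv\big(\omega\otimes(dz/z)^b\big)+\cB+X_{0,\rm red}=\mu X_0.$$
Any given lc place of $(F,B)$ can be made a divisor on $\cX$. If $F$ is canonical and $B=0$, then $\cB=0$.
\end{lemma}

\begin{proof}
Take a log resolution $\mathcal W$ of a model, containing the given place, and shrink $C$. Put $\Lambda=\mu W_0-\frac1b\dv(\omega\otimes(dz/z)^b)$. Let $\Gamma$ be the sum of $W_{0,\rm red}$ and the positive horizontal part of $\Lambda$. Then $K_{\mathcal W}+\Gamma\sim_{\Q,C}\Gamma-\Lambda\ge0$. The horizontal part of $\Gamma-\Lambda$ is exceptional over $F$, and some component of $W_0$ does not occur in $\Gamma-\Lambda$.

Let $\cX$ be a good minimal model of $(\mathcal W,\Gamma)$ over $C$. There $\Gamma-\Lambda$ becomes $cX_0$ with $c\ge0$. Since $\Gamma-\Lambda\ge cW_0$, we have $c=0$. Only components of $\Gamma-\Lambda$ are contracted.
\end{proof}

The next proposition replaces the Stein degree theorem of \cite{O4} in our argument.

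\begin{prop}\label{stein}
Let $(X,B)$ be a geometrically integral Calabi--Yau pair of dimension $k$ over $\K$ that is not klt, and assume $b(K_X+B)\sim0$ with $b\ge2$. Then some lc place over $\bar\K$ has a Galois orbit whose size is bounded in terms of $b$.
\end{prop}

\begin{proof}
Take a dlt model over $\K$, put $S=\round B$, and run a $(-S)$-MMP over $\K$. So we may assume that $X$ is klt and has a Mori fibration $X\to T$ on which $S$ is relatively ample. Put $L=-K_X+aA$, where $A$ is an ample Cartier divisor on $T$ and $a\gg0$ is an integer. Then $L$ is ample and $K_X\preceq L$. The fibers are covered by curves of $L$-degree at most $2k$, by Miyaoka--Mori, so $t_1\le2k$.

Now work over $\bar\K$, on a small $\Q$-factorialization. Let $C$ be the constant of (\ref{round}) for type $b$. Let $d$ be the least index with $t_{d+1}>Ct_d$, and let $F\subset X'$ be the corresponding fiber. If there is no such index, put $d=k$ and $F=X'$. In both cases $t_d\le C^kt_1$, so $L^d\cdot F$ is bounded independently of $a$. For $a\gg0$ this forces $F$ to map to a point of $T$. Hence $S|_F$ is big.

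Write $K_F+\Lambda=(K_X+B)|_F$. Then $b\Lambda$ is integral. We claim that $\Lambda$ has a coefficient equal to $1$. This is clear if $d=k$. If $d<k$, then $b_E=1$ whenever $\ord_ES>0$, because then $\sigma_E\ge1$. So if the claim failed, we would have $K_F+B_F\equiv B_F-\Lambda\ge\eta S|_F$ for some $\eta>0$. Then $K_F+B_F$ would be big, contradicting (\ref{round}).

Let $l$ be the least integer with $(l-1)t_1>2k$. Then $lt_1\le6k$, and $|lL|$ is birational by \eqref{PB}. The fibration is defined over $\K$, since it is canonical. We may take $X'$ defined over $\K$, and such that the mobile part $H$ of $|lL|$ is free. Obtain $\Gamma$ from the positive part of $\Lambda$ by lowering the coefficients equal to $1$ to $1-1/b$. Put
$$L_F=K_F+\Gamma+3kH|_F.$$
This is the big adjoint divisor of a $1/b$-lc pair. Its volume is bounded: for $d<k$ use (\ref{adj})(2) and $lt_d\le6kC^k$, and for $d=k$ push forward to $X$.

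By (\ref{big})(2), a bounded multiple of $L_F$ is Cartier on a minimal model. On that model $\Gamma\cdot L_F^{d-1}\le L_F^d$, since $K_F+3kH|_F$ is pseudo-effective. So only boundedly many components of $\Gamma$ survive on the ample model. By (\ref{neg}) and the claim, at least one of them has coefficient $1$ in $\Lambda$. The divisors of $X'$ that cut out such components form a nonempty Galois invariant set of lc places, of bounded size.
\end{proof}

\begin{proof}[Proof of (\ref{den}) when $(F,B)$ is not klt]
We may assume that $b$ is even. By (\ref{stein}), after a base change of bounded degree there is a geometrically integral lc place $E$. Make it a divisor on the model (\ref{model}). Its closure is normal and meets $X_0$ in a divisor, along which the different has coefficient $1$. So by adjunction the residue of $\omega$ along $E$ is a volume form of a Calabi--Yau pair of dimension $k-1$, with the same $\mu$. We conclude by induction.
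\end{proof}

\begin{lemma}\label{char}
Let $(S,B)$ be a complex Calabi--Yau pair of dimension at most $k$, with a volume form $\omega$ of degree $b$. Let $g$ be an automorphism of the pair of finite order $e$, with $g^*\omega=\zeta\omega$. Then the order of $\zeta$ is bounded in terms of $b$.
\end{lemma}

\begin{proof}
If the pair is klt, apply (\ref{index}) to its quotient by $g$. Otherwise put $z=s^e$, and let $g$ multiply $s$ by a primitive $e$-th root of unity $\xi$. Write $\zeta=\xi^a$. The form $s^{-a}\omega$ descends to the twist $(S\times\operatorname{Spec}\K(s))/\langle g\rangle$ over $\K$, where it has $\mu=-a/(be)$. Apply the case of (\ref{den}) just proved.
\end{proof}

\begin{proof}[Proof of (\ref{den}) when $(F,B)$ is klt]
Apply (\ref{dec}) over $\bar\K$. The cover $F'$ descends to $\K$, because it is characteristic and $\pi_1^{\rm et}(F_{\rm reg})\to\hat\Z$ splits. By (\ref{dec})(3), the factors are defined over $\K(z^{1/k!})$. They have bounded index, and $\mu$ is additive. So we may assume that $F$ is a single factor, with $b=1$ unless $F$ is rationally connected. If $F$ is geometrically abelian, then \cite[Theorem 3.1]{FM} shows that the denominator of $\mu$ divides $\mathrm{lcm}\{y\mid\varphi(y)\le\binom{2k}{k}\}$.

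In the other cases, take the model (\ref{model}). Let $e$ be a common multiple of the multiplicities of $X_0$, and let $\cX'$ be the normalization of the base change $z=s^e$. Its special fiber $X_0'$ is reduced, the crepant pair $(\cX',\cB'+X_0')$ is lc, and $\cX'$ is klt. The sheaf $\cO(b(K_{\cX'}+\cB'+X_0'))$ is generated by
$$\Omega=s^{-be\mu}\,\omega\otimes(ds/s)^b.$$
The automorphism $g:s\mapsto e^{2\pi i/e}s$ multiplies $\Omega$ by $\exp(-2\pi ib\mu)$.

The fiber $X_0'$ is a union of lc centers, so it is Du Bois, and $h^i(\cO_{X_0'})=h^i(\cO_F)$ by \cite{KK}. These numbers are known from the algebra of reflexive forms \cite[Proposition 6.9]{GKP}. Consider
$$\ell_j=\sum_i(-1)^i\operatorname{tr}\big(g^j\mid H^i(\cO_{X_0'})\big).$$
If $F$ is irreducible Calabi--Yau of odd dimension, then Serre duality gives $\ell_1=1-\exp(2\pi i\mu)$. So either $\mu\in\Z$ and we are done, or $\ell_1\ne0$. In the remaining cases the cohomology lies in even degrees and has total dimension at most $k+1$. By the Vandermonde determinant, $\ell_j\ne0$ for some $1\le j\le k+1$.

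By the Lefschetz formula \cite{BFQ}, $g^j$ therefore fixes a point $x\in X_0'$ for some $j\le k+1$. Let $S$ be a component of $X_0$ through the image of $x$, and let $S'$ be its reduced preimage. The pair $(\cX',S')$ is the crepant pullback of $(\cX,S+\sum(1-1/e_i)S_i)$, where the $S_i$ are the other components of $X_0$ and the $e_i$ are their ramification indices. The latter pair is plt, so $S'$ is normal. Hence only one component of $S'$ contains $x$, and $g^j$ preserves it.

By adjunction this component carries a Calabi--Yau pair, with volume form the residue of $\Omega^2$. The automorphism $g^j$ multiplies that form by $\exp(-4\pi ijb\mu)$. Now (\ref{char}) bounds the denominator of $\mu$.
\end{proof}

\begin{proof}[Proof of (\ref{index}) when the pair is not klt]
We may assume that the pair $(X,B)$ is $\Q$-factorial and dlt. Put $S=\round B$, and let $D$ be a component of $B$ with coefficient $c<1$. We first bound the denominator of $c$. Run a $(-S)$-MMP to a Mori fiber space.

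Suppose that $D$ meets $S$ on one of the models. Adjunction gives a Calabi--Yau pair of dimension $k-1$ with a coefficient $(r-1+\sigma)/r$, where $\sigma\le1$ is a sum of coefficients of $B$ in which $c$ occurs. By induction $p\sigma\in\Z$ for a bounded $p$, and property (ii) of $\gamma$ applies to the sum $p\sigma$.

Suppose that $D$ never meets $S$. Every contracted curve meets $S$, so $D$ is never contracted, and it is finite over the base of the Mori fiber space. Then the general fiber is $\P^1$, and $c$ occurs in a sum equal to $2$. Again (ii) applies.

So $bB$ is integral for a bounded $b$. Let $r$ be the order of $b(K_X+B)$ in $\mathrm{Cl}(X)$. The associated cyclic quasi-\'etale cover has a volume form of degree $b$, on which a generator of the Galois group acts by a primitive $r$-th root of unity. By (\ref{char}), $r$ is bounded. This completes the induction on $k$.
\end{proof}

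\section{Effective Iitaka Fibration}

\begin{proof}[Proof of (\ref{rel}) and (\ref{THM})(1)]
Apart from the value of the constant, (\ref{rel}) is contained in (\ref{index}) and (\ref{cbf}).

Let $(X,\Delta)$ be as in (\ref{THM})(1). Passing to a good minimal model does not change the spaces $H^0(\round{m(K_X+\Delta)})$, and the coefficients stay in $\A\cup\{1\}$. So we may assume that $K_X+\Delta$ is semiample, with associated contraction $f:X\to Y$. Choose $l>0$ and $G\in|\round{l(K_X+\Delta)}|$. On a general fiber the effective divisor $G+\{l\Delta\}$ is numerically trivial, hence zero. So the horizontal part of $\Delta$ is rational.

By (\ref{cbf}) there are a bounded $p$ and an lc pair $(Y,B_Y+M)$ of type $p$, with ample adjoint divisor, such that
$$H^0(X,\round{m(K_X+\Delta)})\cong H^0(Y,\round{m(K_Y+B_Y+M)})$$
by pullback, for all multiples $m$ of $p$. By (\ref{big})(3), the right side defines a birational map for a bounded $m$, and then for all its multiples. If $Y$ is a point, the right side is simply nonzero.

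It remains to count the iterations of $\gamma$. For $x\ge1000n^2$ we have $\gamma(x)\ge x!\ge x^{100n^2}$. So a factorial, or one of the polynomial expressions in our proofs, costs one iteration, and costs add when bounds are composed.

In Section 3, let $U\ge1$ bound the cost in dimension less than $n$. The proofs give the following costs in dimension $n$.
\begin{center}
\begin{tabular}{c|c|c|c|c}
(\ref{round})&(\ref{cartier})&(\ref{gap})&(\ref{fano})&(\ref{big})\\ \hline
$2U$&$10U$&$20U$&$40U$&$100U$
\end{tabular}
\end{center}
So Section 3 costs at most $100^n$. In Sections 4 and 5, let $U$ bound both $100^{2k}$ and the cost in dimension less than $k$. The costs in dimension $k$ are as follows.
\begin{center}
\begin{tabular}{c|c|c|c|c}
(\ref{cbf})&(\ref{index}), klt&(\ref{den}), not klt&(\ref{char})&(\ref{index}), (\ref{den})\\ \hline
$3U$&$15U$&$10U$&$20U$&$40U$
\end{tabular}
\end{center}
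Here (\ref{cbf}) is used for fibers of dimension less than $k$. So these sections cost at most $100^{2k+1}$.

The argument above thus costs at most $3\cdot100^{2n+1}+100^n$. Two more iterations take $n+3$ beyond $1000(2n)^2$. One more turns an upper bound into a multiple, since $x!$ divides $\gamma(x)$. The total is less than $10^{4n+3}$. The same count, with $k$ in place of $n$, gives (\ref{rel}).
\end{proof}

\begin{proof}[Proof of (\ref{THM})(2)]
Let sums $\sigma_l=\sum_ia_{l,i}$ of elements of $\A$ decrease strictly to a rational number $q$. After passing to a subsequence and deleting the terms equal to $1$, we may assume that all $a_{l,i}<1$.

If $q=0$, let $X$ be an elliptic curve and let the $H_i$ be distinct points. If $q>0$, write $q=u/v$ with $u\ge2$, let $X=\P^{u-1}$, and let the $H_i$ be general hypersurfaces of degree $v$. Put $\Delta_l=\sum_ia_{l,i}H_i$. The pairs $(X,\Delta_l)$ are log smooth and klt, and the degree of $K_X+\Delta_l$ is positive and tends to $0$. For any fixed $m$ and all large $l$, the divisor $\round{m(K_X+\Delta_l)}$ has degree at most $0$, so it does not define a birational map. Taking products with an abelian surface gives the examples of Kodaira codimension two.
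\end{proof}

\end{document}
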